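\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\Lie}[1]{\mathfrak{#1}}
\newcommand{\sfe}{\mathsf{e}}
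\newcommand{\rk}{\mathrm{rk}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dvol}{\operatorname{dv}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The classification of calorons for arbitrary structure group and holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite energy anti-self-dual connections on $\R^3\times S^1$, for every compact simple structure group and every holonomy at infinity. Each of them is asymptotic to an abelian solution with error $O(r^{-2})$, and each framed moduli space is biholomorphic to a space of based holomorphic maps from $\PP^1$ to the affine flag variety. In particular, the moduli space is non-empty exactly when all the constituent monopole numbers are non-negative, and it is then connected.
\end{abstract}
\maketitle

\section{Introduction}

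This paper is concerned with the classification of \emph{calorons}, that is, anti-self-dual connections of finite energy on $\R^3\times S^1$. The structure group $G$ is any compact simple simply connected Lie group, and no assumption is made on the holonomy at infinity.

The standard boundary condition asks that a caloron approach an abelian solution, specified by a holonomy parameter $\omega$ in the fundamental alcove and a magnetic charge $\gamma$ in the coroot lattice. An identification with this model is called a framing, and it determines an instanton number $n_0$. Writing $\gamma=\sum_{\mu=0}^{\rk}n_\mu\alpha_\mu^\vee$, with $\alpha_0$ the lowest root, one obtains the \emph{constituent monopole numbers} $n_0,\dots,n_\rk$. For $\omega$ in the interior of the alcove, Foscolo--Ross \cite{FR} proved by gluing that the framed moduli space $\cM(\omega,\gamma,n_0)$ is non-empty if all $n_\mu\geq0$, and that it then has dimension $4\sum n_\mu$. They conjectured that these inequalities are also necessary \cite[\S6]{FR}.

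We determine the whole moduli space, for all $\omega$. Let $\cZ(\gamma,n_0)$ be the variety of holomorphic $G^c$--bundles on $\PP^1\times\PP^1$ with $c_2=n_0$, trivialised along the two lines at infinity and equipped with a Borel reduction of degree $\gamma$ along $\PP^1\times\{0\}$. Equivalently, it is the space of based maps of degree $(n_0,\dots,n_\rk)$ from $\PP^1$ to the affine flag variety. Call $(\omega,\gamma)$ \emph{admissible} if $\omega-\gamma/2r$ lies in the closed fundamental alcove for all large $r$. This is only a normalisation: it can always be achieved by changing the framing, and it is automatic for $\omega$ in the open alcove.

\begin{theoremA}
Let $(\omega,\gamma)$ be admissible and $n_0\in\Z$. Then $\cM(\omega,\gamma,n_0)$ is a hyperk\"ahler manifold, biholomorphic to $\cZ(\gamma,n_0)$. It is non-empty if and only if $n_\mu\geq0$ for all $\mu=0,\dots,\rk$. In that case it is connected and has dimension $4(n_0+\dots+n_\rk)$.
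\end{theoremA}

Thus, as a complex manifold, the moduli space does not depend on $\omega$, even when $\omega$ reaches the walls of the alcove. Our second result shows that these moduli spaces contain all calorons.

\begin{theoremB}
Every anti-self-dual $G$--connection on $\R^3\times S^1$ with $L^2$ curvature admits a framing, for a unique admissible pair $(\omega,\gamma)$. The framing can be chosen so that the difference $a$ between the connection and the abelian model satisfies $|\nabla^ka|=O(r^{-2-k})$ for all $k\geq 0$.
\end{theoremB}

The rate is optimal, as a charge $1$ monopole centred away from the origin shows. The semisimple case of both theorems follows by taking products.

Garland--Murray \cite{GM} interpreted calorons as monopoles for the loop group and conjectured that they correspond to holomorphic maps into its flag manifolds. Following Atiyah \cite{Atiyah}, Charbonneau--Hurtubise \cite{CH1} formulated this in terms of bundles on $\PP^1\times\PP^1$, and Theorem A proves the conjecture in that form. The correspondence was known for $SU(2)$ \cite{CH1,CH2} and $SU(n)$ \cite{CH2,Takayama} through Nahm's equations; see \cite{ChH} for the classical groups on multi-Taub--NUT spaces. These methods do not reach the exceptional groups. For general $G$, Norbury \cite{Norbury} constructed an injective map from holomorphic maps to periodic instantons and left open whether it is surjective. The analogous classification of monopoles on $\R^3$ is due to Donaldson \cite{D84}, Hurtubise \cite{Hurtubise} and, for all $G$, Jarvis \cite{J1,J2}. Mendizabal \cite{Mendizabal} obtained the hyperk\"ahler metrics and dimensions of monopole moduli spaces with arbitrary symmetry breaking.

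For unitary bundles with maximal symmetry breaking, the asymptotics in Theorem B go back to Cherkis--Larra\'in-Hubach--Stern \cite{CLS}. Without that assumption, Cherkis--Stern \cite{CS} proved quadratic curvature decay and an asymptotic decomposition with error $o(r^{-1})$, and asked whether the error can be improved to $O(r^{-2})$. Theorem B answers this for calorons. It takes their curvature decay as its starting point, whereas Theorem A is independent of \cite{CS}.

The scheme of proof of Theorem A is a familiar one, used for monopoles in \cite{J1,J2}. In one direction we solve the Hermitian Yang--Mills equation on an exhaustion, using Donaldson's theorem on the Dirichlet problem \cite{D92}. In the other we study scattering along the cylinders $\R\times S^1$. The observation that lets us treat all $G$ and $\omega$ together is that admissibility makes every Fourier mode of the model scattering equation monotone, in a direction given by the sign of the corresponding affine root.

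\subsubsection*{Plan of the paper}
Section \ref{sec:bc} sets up the boundary conditions and Section \ref{sec:par} the holomorphic data. In Section \ref{sec:approx} we attach an approximate caloron to each parabolic bundle, and in Section \ref{sec:exist} we deform it to an exact one. Section \ref{sec:scatter} shows that the resulting map is bijective and Section \ref{sec:moduli} completes the proof of Theorem A. Theorem B is proved in Section \ref{sec:energy}.

\section{Boundary conditions and topological invariants}\label{sec:bc}

We follow the set-up of \cite[\S2]{FR}, but allow the holonomy parameter to lie on the boundary of the alcove.

\subsubsection*{The base manifold}
Let $X=\R^3\times\R/2\pi\Z$, with coordinates $(x,t)$, the flat metric and the orientation $dt\wedge\dvol_{\R^3}$. Other lengths of the circle are obtained by scaling. Put $r=|x|$ and $\rho=\sqrt{1+r^2}$, and let $\Delta$ be the sum of the second partial derivatives. The coordinates
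\[
z=x_1+ix_2,\qquad s=-x_3,\qquad w=e^{s+it}
\]
identify $X$ with the K\"ahler surface $\C\times\C^*$. A connection is anti-self-dual if and only if $F^{0,2}=0$ and $\hat F=0$, where $\hat F$ is the contraction of the curvature with the K\"ahler form. In that case $2\dbar^*\dbar=\nabla^*\nabla$ on sections of any associated bundle.

For a section $\xi$ of a bundle with connection, write $\xi\in\cS^\nu$ if $|\nabla^k\xi|=O(r^{\nu-k})$ for all $k\geq0$. Such bounds are proved on \emph{rescaled balls}: the ball of radius $\rho(p)/100$ about $p$ in the universal cover $\R^4$, dilated to unit size.

\subsubsection*{The structure group}
Fix a maximal torus $T\subset G$ with Lie algebra $\Lie h$ and coroot lattice $\Lambda=\{\xi\in\Lie h:\exp2\pi\xi=1\}$. Roots are real on $\Lie h$, with $[\xi,E_\alpha]=i\alpha(\xi)E_\alpha$. Let $\alpha_1,\dots,\alpha_\rk$ be the simple roots and $\alpha_0$ the lowest root, and normalise the invariant inner product by $|\alpha_0^\vee|^2=2$. The closed alcove $A^+$ is defined by $\alpha_\mu\geq0$ for $\mu\geq1$ and $\alpha_0\geq-1$. We write $\Lie g^c=\Lie n^-\oplus\Lie h^c\oplus\Lie n$ and $\Lie b=\Lie h^c\oplus\Lie n$, with corresponding subgroups $N^-,B\subset G^c$. For $\gamma\in\Lambda$ put $z^\gamma=\exp(-i\gamma\log z)$.

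The Banach Lie algebra $\fL=W^{1,2}(S^1,\Lie g^c)$ is spanned by the orthogonal \emph{modes} $e^{int}E_\alpha$, where we allow $\alpha=0$ and $E_0\in\Lie h^c$. It splits into two closed subalgebras, $\fL=\fL_+\oplus\fL_-$, with projections $\Pi_\pm$. Here $\fL_+$ is spanned by $\Lie b$ and the modes with $n>0$, and $\fL_-$ by $\Lie n^-$ and the modes with $n<0$. Since $|\alpha|\leq1$ on $A^+$,
\begin{equation}\label{eq:sign}
\pm\big(n+\alpha(\xi)\big)\geq0\quad\text{for all $\xi\in A^+$ and all modes of $\fL_\pm$.}
\end{equation}

\subsubsection*{Boundary conditions}
Given $(\omega,\gamma)\in\Lie h\times\Lambda$, the model at infinity is the abelian solution
\[
\A_\infty=A^\gamma+\Phi\,dt,\qquad dA^\gamma=\tfrac12\gamma\dvol_{S^2},\qquad\Phi=\omega-\frac{\gamma}{2r},
\]
regarded as a connection on a $G$--bundle $P_\infty$ over $\{r>0\}$. Explicitly, set
\[
\varphi_\pm=s\,\omega\mp\tfrac12\gamma\log(r\pm s).
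\]
Then $P_\infty$ has sections $\sigma_\pm$ over $\{r\pm s>0\}$, with $\sigma_-=\sigma_+\exp(\gamma\arg z)$, in which the connection form is $\partial_s\varphi_\pm\,dt+\partial_1\varphi_\pm\,dx_2-\partial_2\varphi_\pm\,dx_1$. It follows that
\[
\sfe_\pm=\sigma_\pm\exp(-i\varphi_\pm)
\]
are holomorphic sections of the complexification $P^c_\infty$, and that $\sfe_-=\sfe_+z^\gamma$. In the gauge $\sigma_\pm\exp(-t\omega)$, defined on the universal cover, $\A_\infty$ is bounded in $C^\infty$ on rescaled balls, uniformly for large $r$. So Schauder estimates hold uniformly on these balls.

\begin{definition}
A \emph{framing} of a connection $\A$ on a $G$--bundle $P\to X$ is an isomorphism $f\colon P_\infty\to P$, defined for large $r$, such that $f^*\A=\A_\infty+a$ with $a\in\cS^{-1-\delta}$ for some $\delta>0$. For a \emph{weak framing} we only require $|\nabla^ka|=O(r^{-1-\delta})$ for all $k$. Two weakly framed connections are \emph{equivalent} if there is an isomorphism $\phi$ of bundles with connection such that $f'^{-1}\phi f\to1$ as $r\to\infty$.
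\end{definition}

Composing $f$ with $\exp(t\xi)$, $\xi\in\Lambda$, and with elements of the normaliser of $T$ moves $\Phi$ by the affine Weyl group. For large $r$ the values of $\Phi$ lie in a single closed alcove, which we can move to $A^+$. From now on we therefore assume that $(\omega,\gamma)$ is \emph{admissible}: $\Phi\in A^+$ for all $r\geq R_0$. Equivalently, $\omega\in A^+$, and $\alpha_\mu(\gamma)\leq0$ whenever $\omega$ lies on the $\mu$th wall.

Let $\sD=\nabla_s+i\nabla_t$ be the Cauchy--Riemann operator of $\A_\infty$ along the cylinders $\{z=\text{const}\}$. In the frames $\sigma_\pm$ it acts on a mode by $\partial_s-(n+\alpha(\Phi))$. The holomorphic section of $\ad P^c_\infty$ which equals $w^nE_\alpha$ in the frame $\sfe_\pm$ has norm proportional to
\begin{equation}\label{eq:norm}
e^{(n+\alpha(\omega))s}\,(r\pm s)^{\mp\alpha(\gamma)/2}.
\end{equation}

\begin{lemma}\label{lem:modes}
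Let $v$ be a section of $\ad P^c_\infty$ with $\sD v=0$ on a half-cylinder $\{z\}\times\{\pm s\geq R_0\}\times S^1$.
\begin{enumerate}
\item If the Fourier coefficients of $\Pi_\pm v$ tend to zero as $s\to\pm\infty$, then $\Pi_\pm v=0$.
\item $\Pi_+v=0$ if and only if $v$, written in the frame $\sfe_+$, extends to $w=\infty$ with value in $\Lie n^-$. Likewise $\Pi_-v=0$ if and only if $v$, written in the frame $\sfe_-$, extends to $w=0$ with value in $\Lie b$.
\item If $\Pi_\pm v=0$, then $\|v(s)\|_\fL$ is a non-increasing function of $\pm s$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:sign} and admissibility, the norm \eqref{eq:norm} is non-decreasing in $s$ for modes of $\fL_+$ and non-increasing for modes of $\fL_-$. This gives (1) and (3). Part (2) is read off from the Laurent expansion in $w$.
\end{proof}

\subsubsection*{Instanton number}
As $G$ is $2$--connected, $P_\infty$ has a $t$--independent trivialisation, unique up to homotopy. Composing with $f$ trivialises $P$ near infinity. The \emph{instanton number} $n_0$ is the second Chern number of $P$ relative to this trivialisation, where $c_2$ is represented by $-\frac1{8\pi^2}\langle F\wedge F\rangle$. We define $n_1,\dots,n_\rk$ by $\gamma=\sum_{\mu=0}^\rk n_\mu\alpha_\mu^\vee$, and let $\cM(\omega,\gamma,n_0)$ be the set of equivalence classes of framed calorons with these invariants. The energy of a weakly framed caloron is
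\begin{equation}\label{eq:energy}
\tfrac1{8\pi^2}\|F\|_{L^2}^2=n_0+\langle\omega,\gamma\rangle=n_0\big(1+\alpha_0(\omega)\big)+\sum_{\mu=1}^\rk\tfrac12|\alpha_\mu^\vee|^2n_\mu\,\alpha_\mu(\omega).
\end{equation}
Indeed, for a $t$--independent connection equal to $\A_\infty$ near infinity the Chern--Weil integral is $\langle\omega,\gamma\rangle$, by Stokes' theorem, and $a$ contributes nothing to the boundary term.

\section{Parabolic bundles}\label{sec:par}

Compactify $X$ to $\PP^1\times\PP^1$ by adding the lines $D_0=\{w=0\}$, $D_\infty=\{w=\infty\}$ and $L=\{z=\infty\}$.

\begin{definition}
A \emph{framed parabolic bundle} is a holomorphic $G^c$--bundle $E$ on $\PP^1\times\PP^1$, with a holomorphic section $\tau$ over $L\cup D_\infty$ and a holomorphic $B$--reduction $E_B\subset E|_{D_0}$ containing $\tau(\infty,0)$. It has \emph{degree} $\gamma$ if the line bundle associated with $E_B$ and a character $\lambda$ of $B$ always has degree $-\lambda(\gamma)$. We denote by $\cZ(\gamma,n_0)$ the moduli space of those of degree $\gamma$ with $c_2(E)=n_0$.
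\end{definition}

\begin{theorem}[Braverman--Finkelberg--Gaitsgory {\cite[\S2, \S9]{BFG}}]\label{thm:BFG}
$\cZ(\gamma,n_0)$ is a fine moduli space, isomorphic to the scheme of based maps of degree $(n_0,\dots,n_\rk)$ from $\PP^1$ to Kashiwara's flag scheme of the affine Lie algebra of $\Lie g^c$. It is non-empty if and only if all $n_\mu\geq0$. It is then a smooth connected variety of complex dimension $2\sum n_\mu$.
\end{theorem}

We use two standard consequences of $H^1(\PP^1,\mathcal O)=0$. First, a bundle on $\PP^1$ with unipotent structure group is trivial. Secondly, if a holomorphic family of $G^c$--bundles on $\PP^1$ has a trivial member, then the family is trivial nearby. A holomorphic section along one point of $\PP^1$ then extends uniquely to the whole family, since holomorphic maps $\PP^1\to G^c$ are constant.

\begin{lemma}\label{lem:frames}
Let $E\in\cZ(\gamma,n_0)$. For large $R$ there are unique holomorphic sections $e_0$ of $E$ over $\{R<|z|\leq\infty\}\times\PP^1$ and $e_\pm$ over $\C\times\{R<\pm s\leq\infty\}$ with the following properties.
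\begin{enumerate}
\item $e_0=\tau$ on $L$. Along $D_0$ the sections $e_0,e_-$ lie in $E_B$, and along $D_\infty$ the sections $e_0,e_+$ lie in $\tau N^-$.
\item $e_+=e_0h_+$ and $e_-=e_0z^\gamma h_-$, where $h_\pm$ extend holomorphically to $z=\infty$ and equal $1$ there.
\end{enumerate}
The section $e_0$ is determined by (1) alone. All three sections depend holomorphically on $E$.
\end{lemma}
\begin{proof}
Extend $\tau$ to a section $\tilde e_0$ near $L$ and to a section $e_+$ near $D_\infty$. Along $D_0$ and near $z=\infty$ we have $E_B=\tilde e_0\,\nu(z)B$, with $\nu$ holomorphic, $N^-$--valued and $\nu(\infty)=1$. Put $e_0=\tilde e_0\,\nu(z)$.

Now let $E'$ be the extension of $E|_{\C\times\PP^1}$ across $L$ defined by the frame $e_0z^\gamma$. The reduction $E_B$ extends to a reduction of $E'|_{D_0}$ of degree zero, which is therefore a trivial $B$--bundle. Let $e_-$ be the section of $E'$ near $D_0$ which equals $e_0z^\gamma$ on $L$. It lies in $E_B$ along $D_0$ because it does so at one point.

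Uniqueness follows from $B\cap N^-=\{1\}$ and the constancy of holomorphic maps $\PP^1\to G^c$. Every step works in families.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

Fix $E\in\cZ(\gamma,n_0)$. We construct a framed connection on $E|_X$ that is anti-self-dual up to an error of order $r^{-7/2}$.

\subsection{Local identifications with the model}
Define holomorphic isomorphisms $P^c_\infty\to E$ by
\[
j_0(\sfe_+)=e_0\ \text{ over }\{|z|>R\},\qquad j_\pm(\sfe_\pm)=e_\pm\ \text{ over }\{\pm s>R\}.
\]
After increasing $R$ we have $j_\pm=j_0\exp v_\pm$ on the overlaps, where $v_\pm$ is the holomorphic section of $\ad P^c_\infty$ given by $\log h_\pm$ in the frame $\sfe_\pm$.

\begin{lemma}\label{lem:v}
We have $|v_\pm|\leq C/|z|$ on the part of the overlap where $\pm s\geq r/4$. Moreover, there are $\A_\infty$--parallel sections $c_\pm$ of $\ad P^c_\infty$ over $\{r>0\}$ such that $v_\pm-c_\pm/z\in\cS^{-3/2}$ on the cone $\frac13\leq\pm s/r\leq\frac34$.
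\end{lemma}
\begin{proof}
We treat $v_-$. The argument for $v_+$ is the same with $w^{-1}$ and $\fL_-$ in place of $w$ and $\fL_+$.

Since $h_-(z,0)\in B$ and $h_-(\infty,w)=1$, each root or Cartan component of $\log h_-$ has the form
\[
\big(\ell/z+O(|z|^{-2})+O(|w/z|)\big)\,w^nE_\alpha,
\]
where $\ell$ is a constant, $n=1$ for negative roots and $n=0$ otherwise. The mode $(n,\alpha)$ belongs to $\fL_+$. By admissibility and \eqref{eq:norm}, there are three possibilities on $\{s\leq-r/4\}$:
\begin{itemize}
\item $n+\alpha(\omega)>0$, and $w^nE_\alpha$ decays exponentially in $r$;
\item $n+\alpha(\omega)=0$ and $\alpha(\gamma)\leq-1$, and $w^nE_\alpha$ is $O(r^{-1/2})$;
\item $n+\alpha(\omega)=0=\alpha(\gamma)$, and $w^nE_\alpha$ is a parallel section defined on all of $\{r>0\}$.
\end{itemize}
This proves the first estimate. Let $c_-$ be the sum of the terms $\ell\,w^nE_\alpha$ of the third kind. Then $v_--c_-/z=O(r^{-3/2})$ on the cone $\frac14\leq-s/r\leq\frac45$. This section is holomorphic, hence killed by $\nabla^*\nabla$, and the Schauder estimates bound its derivatives on the smaller cone.
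\end{proof}

\subsection{Gluing}
Let $\chi_\pm$ be smooth functions of $s/r$ with values in $[0,1]$, equal to $0$ for $\pm s/r\leq\frac13$ and to $1$ for $\pm s/r\geq\frac23$. For large $r$, define a smooth isomorphism $j\colon P_\infty^c\to E$ by
\[
j=j_0\exp(\chi_+v_++\chi_-v_-)\ \text{ where }|z|>R,\qquad j=j_\pm\ \text{ where }\chi_\pm=1.
\]
The cut-offs create an error of order $r^{-3}$, whose leading term we cancel explicitly. The functions
\[
\eta_\pm=\partial_z\log(r\mp s)=\frac{r\pm s}{2rz}
\]
are harmonic away from the axis $\{z=0\}$. The functions $\psi_\pm=\eta_\pm-\chi_\pm/z$ are homogeneous of degree $-1$, and they are smooth on $\R^3\setminus\{0\}$ because $\eta_++\eta_-=1/z$. Set
\[
f_E=j\circ\exp(\psi_+c_++\psi_-c_-).
\]
The image $f_E(P_\infty)$ is a $G$--reduction of $E$ for large $r$. Extend it arbitrarily to a $G$--reduction $P_E$ of $E|_X$, and let $\A_E$ be the Chern connection of $P_E$.

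\begin{prop}\label{prop:approx}
We have $f_E^*\A_E-\A_\infty\in\cS^{-2}$ and $\hat F_{\A_E}\in\cS^{-7/2}$. The instanton number of $(\A_E,f_E)$ is $n_0$.
\end{prop}
\begin{proof}
On each of the cones $\{|s|<\frac34r\}$ and $\{\pm s>\frac23r\}$ we have $f_E=j_\bullet\circ g$. Here $j_\bullet$ is holomorphic and $g=1+\zeta+\cS^{-2}$ with $\zeta\in\cS^{-1}$. Hence $a=f_E^*\A_E-\A_\infty$ has $(0,1)$--part
\[
g^{-1}\dbar g=\dbar\zeta+\cS^{-3}\subset\cS^{-2}.
\]
Up to $\cS^{-4}$, therefore, $\hat F_{\A_E}$ is a constant real-linear function of $\nabla^*\nabla\zeta$. On the cones $\{\pm s>\frac23r\}$ we have $\zeta=\psi_+c_++\psi_-c_-$, which is harmonic there. On the middle cone,
\[
\zeta=\sum_\pm\eta_\pm c_\pm+\sum_\pm\chi_\pm\big(v_\pm-c_\pm/z\big).
\]
The first sum is harmonic and the second lies in $\cS^{-3/2}$. This proves the estimates.

The instanton number depends only on the homotopy class of $f_E$ as a map of $G^c$--bundles, so we may replace $f_E$ by $j$. We may also deform $\chi_\pm$ linearly to the function equal to $\chi(|z|)$ for $\pm s>0$ and to zero otherwise, where $\chi=1$ on $[0,2R]$ and $\chi=0$ on $[3R,\infty)$. Extend $P^c_\infty$ over $D=D_0\cup D_\infty\cup L$, using the frame $\sfe_+$ along $D_\infty\cup L$ and the frame $\sfe_-$ along $D_0\setminus L$. The deformed map $j$ extends to an isomorphism with $E$ over a neighbourhood of $D$.

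The frames $\sfe_\pm$ are $t$--independent. So the extension of $P_\infty^c$ is pulled back from the three-dimensional quotient of this neighbourhood by the circle, where it is trivial. Thus a $t$--independent trivialisation extends over $D$, and the relative Chern number equals $c_2(E)$.
\end{proof}

\section{Existence and uniqueness}\label{sec:exist}

We deform $\A_E$ to a caloron by a complex gauge transformation, using the following result.

\begin{theorem}[Donaldson \cite{D92}]\label{thm:Dirichlet}
Let $\mathcal V$ be a holomorphic vector bundle over a compact connected K\"ahler manifold with non-empty smooth boundary. Every smooth Hermitian metric on $\mathcal V$ over the boundary extends to a unique smooth metric $H$ with $\hat F_H=0$.
\end{theorem}

\begin{prop}\label{prop:exist}
There is a section $\xi\in\cS^{-1}$ of $\ad P_E$ such that the Chern connection of the reduction $e^{i\xi}P_E\subset E|_X$ is anti-self-dual.
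\end{prop}
\begin{proof}
Let $H_0$ be the metric on $\ad E$ induced by $P_E$. For large $\ell$, let $H$ be the solution of $\hat F_H=0$ on $\Omega_\ell=\{r\leq\ell\}$ with boundary value $H_0$. The function $\log\det(H_0^{-1}H)$ is harmonic and zero on the boundary, so $\det(H_0^{-1}H)=1$.

\emph{The structure group.} The Lie bracket is a holomorphic section $\mathsf b$ of $\Lambda^2(\ad E)^*\otimes\ad E$, so $|\mathsf b|_H^2$ is subharmonic. It is therefore at most its boundary value, the constant $|\mathsf b|^2_{H_0}$. At a point write $H=H_0e^\kappa$, with $\kappa$ Hermitian and trace-free, and consider the function
\[
\lambda\mapsto|\mathsf b|^2_{H_0e^{\lambda\kappa}}=\langle e^{\lambda\kappa}\cdot\mathsf b,\mathsf b\rangle_{H_0}.
\]
Its derivative at $0$ is a $G$--invariant linear function of $\kappa$. By Schur's lemma it is a multiple of $\tr\kappa$, so it vanishes. The function is strictly convex unless $\kappa\cdot\mathsf b=0$. Comparing $\lambda=0$ and $\lambda=1$ shows that $\kappa$ is a derivation. Hence $\kappa=-2i\ad\xi$ with $\xi\in\ad P_E$, and $H$ is the metric of $e^{i\xi}P_E$.

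\emph{The $C^0$ estimate.} Let $\vartheta>0$ be the decaying solution of $-\Delta\vartheta=\rho^{-7/2}$ on $\R^3$, so that $\vartheta=O(\rho^{-1})$. On the projectivisation of $\ad E|_{\Omega_\ell}$ consider
\[
\Upsilon(v)=\log|v|_H^2-\log|v|_{H_0}^2-M\vartheta.
\]
Suppose that $\Upsilon$ attains its maximum at a vector over an interior point $p$. Extend this vector to a local holomorphic section $v$ with $\nabla^{H_0}v(p)=0$. Then $\Delta\log|v|_H^2\geq0$ because $\hat F_H=0$, while $|\Delta\log|v|^2_{H_0}|\leq C|\hat F_{H_0}|$ at $p$. By Proposition \ref{prop:approx}, $\Delta\Upsilon(v)>0$ at $p$ if $M$ is large, independently of $\ell$. This is a contradiction.

So the maximum is attained over the boundary, and $H\leq e^{M\vartheta}H_0$. Since the determinants agree, $|\xi|\leq C\rho^{-1}$ uniformly in $\ell$.

\emph{Derivative estimates.} We recall the standard interior estimate (cf.\ \cite{BS}). Suppose that $\hat F_H=0$ and that $C^{-1}\leq H\leq C$ in a holomorphic frame over a ball in $\C^2$. Put $\theta_k=H^{-1}\partial_kH$. The Bianchi identity gives $\nabla^*\nabla\theta_k=0$, so $|\theta_k|_H$ is subharmonic. The equation reads
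\begin{equation}\label{eq:HYM}
\tfrac14\Delta H=\sum_k\partial_{\bar k}H\,H^{-1}\partial_kH .
\end{equation}
Its trace gives $\Delta\tr H\geq c\sum|\theta_k|^2$, which bounds $\theta_k$ in $L^2$ on smaller balls. The mean value inequality then bounds $\theta_k$ pointwise, and \eqref{eq:HYM} bounds all derivatives of $H$.

Consequently a subsequence converges in $C^\infty_{\rm loc}$, as $\ell\to\infty$, to a solution on $X$ with $|\xi|\leq C\rho^{-1}$. On the rescaled ball about a distant point $p$, use the holomorphic frame
\[
j_\bullet(\sfe_\pm)\exp\big(i\omega(s+it)\big)\,r(p)^{\pm\gamma/2},
\]
choosing the indices according to a cone that contains the ball. In this frame $H_0^{\pm1}$ are uniformly bounded in $C^\infty$, and so $H^{\pm1}$ are too. Subtracting the equations for $H$ and $H_0$ gives a linear elliptic system for $H-H_0$. Its coefficients are bounded in $C^\infty$ and its right-hand side is $O(r^{-3/2})$ in every $C^k$. The Schauder estimates give $\xi\in\cS^{-1}$.
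\end{proof}

The map $f=e^{i\xi}f_E$ is a framing of this caloron, with $a\in\cS^{-2}$ and instanton number $n_0$. To characterise the caloron we use the following notion.

\begin{definition}
Let $(\A,f)$ and $(\A',f')$ be weakly framed connections with $F^{0,2}=0$. An \emph{asymptotic isomorphism} between them is a holomorphic isomorphism $\phi\colon P^c\to P'^c$ such that $f'^{-1}\phi f$ is bounded, and tends to $1$ as $|z|\to\infty$ uniformly in $w$.
\end{definition}

\begin{lemma}\label{lem:unique}
An asymptotic isomorphism between weakly framed calorons is an equivalence, and it satisfies $f'^{-1}\phi f=1+O(r^{-\delta})$.
\end{lemma}
\begin{proof}
The squared Hilbert--Schmidt norm $q=|\Ad\phi|^2$ is bounded and subharmonic. Since $\Ad\phi$ has determinant $1$, we have $q\geq\dim G$, with equality exactly where $\phi(P)=P'$. On the tube $\{|z|\leq\ell\}$ the harmonic function $\cosh(s/\ell)\cos(x_1/\ell)$ is positive and tends to infinity with $|s|$. Hence, for every $\varepsilon>0$,
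\[
q\leq\sup_{|z|=\ell}q+\varepsilon\cosh(s/\ell)\cos(x_1/\ell)
\]
on the tube. Letting $\varepsilon\to0$ and then $\ell\to\infty$ gives $q\equiv\dim G$. So $\phi$ is unitary and holomorphic, and therefore preserves the connections.

It follows that $\tilde\phi=f'^{-1}\phi f$ satisfies $\nabla_{\A_\infty}\tilde\phi=\tilde\phi a-a'\tilde\phi=O(r^{-1-\delta})$. Integrating along rays gives $\tilde\phi=1+O(r^{-\delta})$ away from the axis, and hence everywhere by continuity.
\end{proof}

We have thus defined a map
\[
\Theta\colon\cZ(\gamma,n_0)\longrightarrow\cM(\omega,\gamma,n_0).
\]
Up to equivalence, $\Theta(E)$ is the only weakly framed caloron that is asymptotically isomorphic to $(\A_E,f_E)$.

\section{Scattering}\label{sec:scatter}

In this section we show that $\Theta$ is a bijection.

\begin{prop}\label{prop:inj}
$\Theta$ is injective.
\end{prop}
\begin{proof}
If $\Theta(E)=\Theta(E')$, there is a holomorphic isomorphism $\phi\colon E|_X\to E'|_X$ with $f_{E'}^{-1}\phi f_E\to1$ as $r\to\infty$. Locally uniformly in $z$, we can then write $j_\pm'^{-1}\phi j_\pm=\exp v$ for $\pm s$ large, where $v$ is holomorphic and tends to zero. By Lemma \ref{lem:modes}, $\phi$ extends to an isomorphism over $\C\times\PP^1$ that maps $E_B$ to $E'_B$ and $\tau N^-$ to $\tau'N^-$.

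For large $|z|$ write $\phi(e_0)=e_0'\phi_0$. Then $\phi_0$ is holomorphic on $\{z\}\times\PP^1$, hence independent of $w$. It lies in $B$ at $w=0$ and in $N^-$ at $w=\infty$, so $\phi_0=1$. Thus $\phi$ extends across $L$ and maps $\tau$ to $\tau'$ on $L$. It then does so on $D_\infty$ as well.
\end{proof}

For surjectivity, let $(\A,f)$ be a weakly framed caloron, with $f^*\A=\A_\infty+a$. For large $R\geq R_0$ consider the regions
\[
U_0=\{|z|>R\},\qquad U_\pm=\{\pm s\geq R\}.
\]
Each is a union of cylinders $\{z\}\times I\times S^1$, where $I$ is $\R$ or a half-line. We use the frame $\sigma_+$ on $U_0$ and $U_+$, and $\sigma_-$ on $U_-$. Let $\cB$ be the space of bounded continuous maps $u\colon I\to\fL$ such that $\Pi_+u\to0$ as $s\to+\infty$ and $\Pi_-u\to0$ as $s\to-\infty$. Each condition is imposed only if $I$ has that end. Since $\fL_\pm$ are subalgebras, $\cB$ is a Banach Lie algebra.

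\begin{lemma}\label{lem:scatter}
If $R$ is large, then on each of $U_0,U_+,U_-$ there is a smooth complex gauge transformation $g=\exp u$ of $P_\infty^c$ such that
\[
(fg)^*\dbar_\A=\dbar_{\A_\infty}+\beta\,d\bar z,\qquad\sD\beta=0.
\]
For each $z$, both $u$ and $\beta$ belong to $\cB$, and $\|u\|_\cB\leq C\max(R,|z|)^{-\delta}$.
\end{lemma}
\begin{proof}
Put $b=a_s+ia_t$. The $d\bar w$ component of $(fg)^*\dbar_\A-\dbar_{\A_\infty}$ vanishes if $(\sD g)g^{-1}=-b$, that is, if
\[
\sD u=-\frac{\ad u}{e^{\ad u}-1}\,b .
\]
Let $W(s,s')$ act on the mode $(n,\alpha)$ by $\exp\int_{s'}^s(n+\alpha(\Phi))$, and define
\[
(Kh)(s)=\int_{s'\in I,\ s'<s}W(s,s')\Pi_-h(s')\,ds'-\int_{s'\in I,\ s'>s}W(s,s')\Pi_+h(s')\,ds'.
\]
By \eqref{eq:sign} both kernels have operator norm at most $1$. So $K\colon L^1(I,\fL)\to\cB$ is a right inverse of $\sD$ of norm at most $1$. Moreover $\|b\|_{L^1(I,\fL)}\leq C\max(R,|z|)^{-\delta}$. For large $R$ the map
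\[
u\mapsto-K\,\frac{\ad u}{e^{\ad u}-1}\,b
\]
is therefore a contraction on a small ball in $\cB$, and its fixed point satisfies the stated bound.

In our frames the connection form of $\A_\infty$ is bounded with all its derivatives, locally uniformly in $z$. Hence $b$ is a smooth function of $z$ with values in $L^1(I,\fL)$. The operator $K$ is also smooth in $z$, because the $z$--derivatives of $1/r$ are integrable in $s$. So $u$ is a smooth function of $z$ with values in $\cB$. Elliptic regularity along the cylinders, applied to $u$ and its $z$--derivatives, shows that $u$ is smooth in all variables.

The remaining component is
\[
\beta=\frac{1-e^{-\ad u}}{\ad u}\,\nabla_{\bar z}u+e^{-\ad u}a_{\bar z}.
\]
It lies in $\cB$, because $a_{\bar z}\to0$ and the connection form of $\A_\infty$ is bounded and $\Lie h$--valued. Finally, $F_\A^{0,2}=0$ gives $\sD\beta=0$.
\end{proof}

\begin{prop}\label{prop:surj}
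Every weakly framed caloron with invariants $(\omega,\gamma,n_0)$ is equivalent to $\Theta(E)$ for some $E\in\cZ(\gamma,n_0)$.
\end{prop}
\begin{proof}
Denote the output of Lemma \ref{lem:scatter} on the three regions by $g_0,g_\pm$ and $\beta_0,\beta_\pm$.

\emph{Extension over $D_0$ and $D_\infty$.} By Lemma \ref{lem:modes} and Cauchy's formula, $\beta_\pm$, written in the frame $\sfe_\pm$, extends smoothly over the divisor. It takes values in $\Lie n^-$ on $D_\infty$ and in $\Lie b$ on $D_0$. Extend $P^c$ over $\C\times\PP^1$ by declaring $fg_\pm\sfe_\pm$ to be smooth frames. The operator $\dbar+\beta_\pm d\bar z$ is smooth and integrable, so it defines a holomorphic structure. The two frames generate a holomorphic $B$--reduction $E_B$ over $D_0\setminus L$ and a holomorphic $N^-$--reduction over $D_\infty\setminus L$.

\emph{Extension over $L$.} Applying Lemma \ref{lem:modes}(1) at both ends of the cylinder gives $\beta_0=0$. Thus $e_0=fg_0\sfe_+$ is a holomorphic section over $U_0$. By the Baker--Campbell--Hausdorff formula, $g_0^{-1}g_\pm=\exp u_\pm'$ with $u'_\pm\in\cB$, and $\sD u'_\pm=0$. So $u'_\pm$ extends over the divisor in the same way as $\beta_\pm$. Hence $e_0$ extends holomorphically over $\{R<|z|<\infty\}\times\PP^1$ and lies in both reductions.

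Use $e_0$ to extend the bundle and the two reductions across $L$, and call the result $E$. The $N^-$--bundle on $D_\infty$ is trivial. Let $\tau$ be its section which equals $e_0$ at $z=\infty$, and set $\tau=e_0$ on $L$. The smooth section $fg_-\sfe_-$ of $E_B$ over $\C$ equals $e_0z^\gamma\exp u_-'$ for large $|z|$, so $E_B$ has degree $\gamma$. Therefore $E$ is a framed parabolic bundle of degree $\gamma$, and $e_0$ is the section of Lemma \ref{lem:frames}.

\emph{Comparison of framings.} We claim that the identity of $P^c=E|_X$ is an asymptotic isomorphism between $(\A,f)$ and $(\A_E,f_E)$. For large $|z|$ we have $j_0=fg_0$, and $j_0^{-1}f_E=1+O(|z|^{-1})$ by Lemma \ref{lem:v}. So $f^{-1}f_E\to1$ uniformly as $|z|\to\infty$.

It remains to bound $f^{-1}j_\pm$ as $s\to\pm\infty$, for $z$ in a compact set. Write $j_\pm=fg_\pm q_\pm$. In the frame $\sfe_\pm$, the map $q_\pm$ is holomorphic in $w$ and smooth up to the divisor, where it takes values in $N^-$ or $B$ respectively. Near $D_0$ we can thus write
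\[
q_-=k(z)\exp(\nu(z))\exp(v(z,w)),\qquad k\in T^c,\quad\nu\in\Lie n,\quad v(z,0)=0.
\]
The first factor is bounded, and the other two are bounded by Lemma \ref{lem:modes}(3). The same argument applies to $q_+$, which proves the claim.

By Lemma \ref{lem:unique}, $(\A,f)$ is equivalent to $\Theta(E)$. In particular $c_2(E)=n_0$.
\end{proof}

\section{The moduli space}\label{sec:moduli}

We now put a smooth structure on $\cM=\cM(\omega,\gamma,n_0)$, as is done in \cite[\S7]{FR} for generic $\omega$, and show that $\Theta$ is a biholomorphism.

\subsection{Linear analysis}
Fix $\delta=\frac34$. Let $C^{k,1/2}_\nu$ be the space of sections whose $C^{k,1/2}$ norm on the rescaled ball about $p$ is at most $C\rho(p)^\nu$, with the best constant $C$ as norm.

\begin{lemma}\label{lem:linear}
Let $\A$ be a framed connection with $a\in\cS^{-1-\delta}$. Then $\nabla^*\nabla\colon C^{k+2,1/2}_{-\delta}\to C^{k,1/2}_{-2-\delta}$ is an isomorphism.
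\end{lemma}
\begin{proof}
We have $-\Delta\rho^{-\delta}\geq\delta(1-\delta)\rho^{-2-\delta}$. By Kato's inequality and the maximum principle, the solutions of $\nabla^*\nabla u=h$ on $\Omega_\ell$ with zero boundary values satisfy $|u|\leq C\|h\|\rho^{-\delta}$. Letting $\ell\to\infty$ and applying the Schauder estimates proves surjectivity. Injectivity follows from the maximum principle.
\end{proof}

Framed bundles with a given instanton number are isomorphic, so we may work on a fixed one. By Propositions \ref{prop:exist} and \ref{prop:surj}, each point of $\cM$ has a representative with $a\in\cS^{-2}$. We give $\cM$ the quotient topology from the $C^{1,1/2}_{-1-\delta}$ norm. Integrating along rays as in Lemma \ref{lem:unique} shows that an equivalence $\phi$ between $\A+a$ and $\A+a'$ satisfies
\[
\|\phi-1\|_{C^{2,1/2}_{-\delta}}\leq C\|a-a'\|_{C^{1,1/2}_{-1-\delta}}
\]
for $a,a'$ in a bounded set. So the gauge group acts freely, and $\cM$ is Hausdorff by the Arzel\`a--Ascoli theorem.

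The operator $D_\A=d_\A^*\oplus d_\A^+$, suitably normalised, satisfies $D_\A D_\A^*=\nabla^*\nabla$. By Lemma \ref{lem:linear} it has a bounded right inverse, and Coulomb slices exist. The usual argument \cite[\S4.2]{DK} then makes $\cM$ a Banach manifold with tangent space $\ker D_\A$. Solutions in a slice lie in $\cS^{-1-\delta}$ by elliptic regularity. Since $\delta>\frac12$, tangent vectors are in $L^2$ and integration by parts produces no boundary terms. The $L^2$ metric is therefore hyperk\"ahler, by the standard quotient construction. We use the complex structure given by multiplication by $i$ on $a^{0,1}$.

\subsection{Dependence on the bundle}

\begin{prop}\label{prop:holo}
$\Theta$ is smooth and its differential is complex linear.
\end{prop}
\begin{proof}
Let $E_y$ be the universal family over a small neighbourhood of $y_0\in\cZ(\gamma,n_0)$. By Lemma \ref{lem:frames} the maps $f_{E_y}$ depend holomorphically on $y$, and the estimates of Section \ref{sec:approx} are uniform in $y$.

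There are smooth isomorphisms $\iota_y\colon E_{y_0}|_X\to E_y|_X$, holomorphic in $y$, with $\iota_{y_0}=1$ and $\iota_yf_{E_{y_0}}=f_{E_y}$ for large $r$. Indeed, local trivialisations of the family provide such maps on finitely many open sets covering the remaining compact region. Two such maps $\iota,\iota'$ are patched by $\iota\exp(\chi\log(\iota^{-1}\iota'))$, with $\chi$ a cut-off function.

Let $\A$ be the caloron $\Theta(y_0)$, on $P\subset E_{y_0}$. Then $\iota_y^*\dbar_{E_y}=\dbar_\A+\beta_y$, where $y\mapsto\beta_y$ is a holomorphic map into $C^{k,1/2}_{-1-\delta}$ for every $k$. For a section $\xi\in C^{2,1/2}_{-\delta}$ of $\ad P$, let $\A(y,\xi)$ be the connection on $P$ with Cauchy--Riemann operator $e^{-i\xi}(\dbar_\A+\beta_y)e^{i\xi}$. The map $(y,\xi)\mapsto\hat F_{\A(y,\xi)}\in C^{0,1/2}_{-2-\delta}$ is smooth. Its derivative in $\xi$ at $(y_0,0)$ is a non-zero multiple of $\nabla^*\nabla$.

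The implicit function theorem gives a smooth family $\xi(y)$ with $\A(y,\xi(y))$ anti-self-dual, and $\xi(y)\in\cS^{-\delta}$ by elliptic regularity. This caloron is asymptotically isomorphic to $\A_{E_y}$, so it represents $\Theta(y)$. Hence $\Theta$ is smooth. The $(0,1)$--part of $d\Theta(\dot y)\in\ker D_\A$ differs from $\dot\beta$ by an element of $\dbar\,C^{2,1/2}_{-\delta}$ and is killed by $\dbar^*$. It therefore equals
\[
\dot\beta-\dbar(\dbar^*\dbar)^{-1}\dbar^*\dot\beta,
\]
which is complex linear in $\dot y$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Propositions \ref{prop:inj}, \ref{prop:surj} and \ref{prop:holo}, $\Theta$ is a continuous bijection from $\cZ=\cZ(\gamma,n_0)$ to the Hausdorff Banach manifold $\cM$. We check that their dimensions agree. Write $\cZ$ as a countable union of compact sets $K_i$. By Baire's theorem, every chart of $\cM$ contains a non-empty open set $O$ lying in some $\Theta(K_i)$. As $\Theta|_{K_i}$ is a homeomorphism onto its image, $O$ is homeomorphic to the open subset $\Theta^{-1}(O)$ of $\cZ$. So $\cM$ is finite-dimensional, and each of its components has the same dimension as $\cZ$.

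Thus $\Theta$ is a holomorphic bijection between complex manifolds of equal dimension, hence a biholomorphism. The remaining assertions follow from Theorem \ref{thm:BFG}.
\end{proof}

\begin{remark*}
The necessity of $n_\mu\geq0$ can be seen without Theorem \ref{thm:BFG}. If one moduli space with invariants $(\gamma,n_0)$ is non-empty, then Propositions \ref{prop:surj} and \ref{prop:exist} produce calorons with these invariants for every $\omega$ in the open alcove. So \eqref{eq:energy} is non-negative on all of $A^+$. At the vertex opposite the $\mu$th wall it is a positive multiple of $n_\mu$. This completes the third of the approaches proposed in \cite[\S6]{FR}.
\end{remark*}

\begin{example}
Let $G=SU(2)$ and $\omega=0$. The admissible charges are $\gamma=-k\alpha_1^\vee$ with $k\geq0$, and $n_1=n_0-k$. Calorons with trivial holonomy at infinity and these invariants exist exactly when $n_0\geq k$. They form a connected manifold of dimension $8n_0-4k$.
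\end{example}

\section{Finite energy calorons}\label{sec:energy}

We now remove the boundary conditions. The starting point is the following result, which we apply to the adjoint bundle.

\begin{theorem}[Cherkis--Stern \cite{CS}]\label{thm:CS}
An anti-self-dual unitary connection on a Hermitian vector bundle over $X$ with $F\in L^2$ satisfies $|F|=O(r^{-2})$.
\end{theorem}

Let $\A$ be a caloron with $|F|=O(r^{-2})$. In this section the classes $\cS^\nu$ are defined using $\A$. The curvature is bounded on rescaled balls, so the regularity theory for instantons gives $F\in\cS^{-2}$. We use the following consequence of interpolation on rescaled balls: if $\xi\in\cS^\nu$ and $|\xi|=O(r^{\nu'})$, then $\xi\in\cS^{\nu''}$ for every $\nu''>\nu'$. Write $\cS^{-\infty}=\bigcap_\nu\cS^\nu$.

\subsection{Reduction to a monopole}

\begin{lemma}\label{lem:Higgs}
For large $r$ there is a section $\Psi\in\cS^{-1}$ of $\ad P$ such that $\nabla_t\Psi=0$ and $F_{kt}-\nabla_k\Psi\in\cS^{-\infty}$ for $k=1,2,3$.
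\end{lemma}
\begin{proof}
Let $m$ be the holonomy around the circles, a section of $\Ad P$, normalised so that $d+\omega\,dt$ has holonomy $\exp2\pi\omega$. Then $\nabla_tm=0$. Up to sign, $m^{-1}\nabla_km$ is the integral around the circle of the parallel translates of $F_{kt}$. Hence $\nabla m\in\cS^{-2}$, and $m$ lies within $O(r^{-1})$ of a fixed conjugacy class $\mathcal C\subset G$.

By the tubular neighbourhood theorem, an element near $\mathcal C$ factors uniquely as $m=m_0\exp2\pi\Psi$, with $m_0\in\mathcal C$ and $\Psi$ small and fixed by $\Ad m_0$. The factors are smooth equivariant functions of $m$. So $\Psi\in\cS^{-1}$ and $\nabla_t\Psi=0$. The connection $\A'=\A-\Psi\,dt$ has holonomy $m_0$ and defines the same classes $\cS^\nu$. Its curvature component $\xi=F'_{kt}=F_{kt}-\nabla_k\Psi$ lies in $\cS^{-2}$.

The spectrum of $\nabla'_t$ on a circle depends only on $\mathcal C$, so it has a uniform gap around $0$. Let $\xi_0$ be the $L^2(S^1)$--projection of $\xi$ onto $\ker\nabla'_t$. For every $N\geq 1$,
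\[
|\xi-\xi_0|\leq C_N\sup_{S^1}|(\nabla_t')^N\xi|=O(r^{-2-N}).
\]
Therefore $m_0^{-1}\nabla_km_0=\pm2\pi\xi_0+O(r^{-N})$ for all $N$. The left-hand side is tangent to $\mathcal C$, hence orthogonal to $\ker(\Ad m_0-1)$, and this kernel contains $\xi_0$. So $\xi_0$, and with it $\xi$, is $O(r^{-N})$ for all $N$. By interpolation $\xi\in\cS^{-\infty}$.
\end{proof}

\subsection{The rate of convergence}
Put $\Gamma=-2r\Psi\in\cS^0$. For the model solution this section is the magnetic charge.

\begin{lemma}\label{lem:rate}
$\nabla\Gamma\in\cS^{-5/4}$.
\end{lemma}
\begin{proof}
Restrict to the slice $\{t=0\}$ and call the restricted connection $A$. By anti-self-duality and Lemma \ref{lem:Higgs}, $F_A-\ast d_A\Psi\in\cS^{-\infty}$. The Bianchi identity then gives $d_A^*d_A\Psi\in\cS^{-\infty}$. Put $\lambda=\log r$ and $J(\lambda)=\frac12\int_{S^2}|\Gamma|^2$. Since $r^2\Delta(r^{-1}\,\cdot\,)=r^{-1}(\partial_\lambda^2-\partial_\lambda+\Delta_{S^2})$, we find
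\[
J''-J'=\int_{S^2}r^2|d_A\Gamma|^2+O(r^{-1}).
\]
As $J$ and $J'$ are bounded, $r|d_A\Gamma|$ is square integrable on the cylinder $[\lambda_0,\infty)\times S^2$. It is also uniformly Lipschitz there, so it tends to zero.

To obtain a rate we lift through the Hopf map $\pi\colon\R^4\setminus\{0\}\to\R^3\setminus\{0\}$, following Kronheimer \cite{Kronheimer}. The flat metric on $\R^4$ is $Vg_{\R^3}+V^{-1}\theta^2$, where $V=1/2r$ and $d\theta=-\ast dV$. The connection $\tilde A=\pi^*A-\Gamma\theta$ has curvature
\[
\tilde F=-V\ast d_A\Gamma-d_A\Gamma\wedge\theta
\]
up to a term that decays rapidly with all its derivatives, and the displayed form is anti-self-dual. Pass to the conformal cylinder $\R\times S^3$, with coordinate $\varsigma=\frac12\log2r$. There $|\tilde F|$ is a constant multiple of $r|d_A\Gamma|$ up to a rapidly decaying error, so $|\tilde F|\to0$.

On this cylinder the Hodge Laplacian on $2$--forms is $\nabla^*\nabla+2$, plus a term linear in $\tilde F$ (see \cite[\S6]{FU}). Moreover $d_{\tilde A}\tilde F=0$, and $d^*_{\tilde A}\tilde F=2d_{\tilde A}^*\tilde F^+$ decays rapidly with its derivatives. By Kato's inequality,
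\[
\Delta|\tilde F|\geq\big(2-C|\tilde F|\big)|\tilde F|-Ce^{-\varsigma}\geq\tfrac32|\tilde F|-Ce^{-\varsigma}
\]
for large $\varsigma$, wherever $\tilde F\neq0$. For large $M$, the function $|\tilde F|-Me^{-\varsigma}$ therefore has no positive maximum on a half-cylinder $\{\varsigma\geq\varsigma_0\}$. Hence $|\tilde F|\leq Me^{-\varsigma}$, that is, $|d_A\Gamma|=O(r^{-3/2})$.

Since $\nabla_t\Gamma=0$ and $\nabla_t\nabla\Gamma=O(r^{-2})$, we have $|\nabla\Gamma|=O(r^{-3/2})$ for all $t$. Interpolation finishes the proof.
\end{proof}

\subsection{Construction of the framing}

\begin{proof}[Proof of Theorem B]
By Theorem \ref{thm:CS} the last two lemmas apply. With $\delta=\frac14$, they give
\begin{equation}\label{eq:F}
F-\tfrac12\Gamma\big(\dvol_{S^2}+r^{-2}dr\wedge dt\big)\in\cS^{-2-\delta},\qquad\nabla\Gamma\in\cS^{-1-\delta}.
\end{equation}
Use radial parallel transport to regard $\A$ and $\Gamma$ as paths $\A(r)$ and $\Gamma(r)$ on a fixed bundle over $S^2\times S^1$. In the product metric of $S^2\times S^1$, \eqref{eq:F} gives
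\[
\partial_r\Gamma=O(r^{-1-\delta}),\qquad\partial_r\A=\tfrac12r^{-2}\Gamma\,dt+b_{S^2}+b_t\,dt,
\]
where $b_{S^2}=O(r^{-1-\delta})$ is tangent to $S^2$ and $b_t=O(r^{-2-\delta})$. The same bounds hold for all $\A(r)$--covariant derivatives along $S^2\times S^1$. If $\A(r)$ is bounded in $C^{k-1}$, they hold in $C^k$, and then $\A(r)$ is bounded in $C^k$ by integration. By induction, $\A(r)$ and $\Gamma(r)$ converge in $C^\infty$ to limits $\A_*$ and $\Gamma_*$. Integrating from infinity gives
\[
\A=\A_*-\frac{\Gamma_*}{2r}\,dt+a,\qquad|\nabla^ka|=O(r^{-1-\delta})\ \text{ for all }k,
\]
where the norms are again those of $X$. Radial derivatives of $a$ are estimated by differentiating the equation for $\partial_r\A$.

By \eqref{eq:F}, $\Gamma_*$ is $\A_*$--parallel and $F_{\A_*}=\frac12\Gamma_*\dvol_{S^2}$. The holonomy group of $\A_*$ is thus generated by $\exp\R\Gamma_*$ and one element of the centraliser of $\Gamma_*$. This centraliser is connected, so the holonomy group lies in a maximal torus, which we may take to be $T$. A $T$--connection on $S^2\times S^1$ is determined up to isomorphism by its curvature and its holonomy around one circle. Hence $\A_*\cong A^\gamma+\omega\,dt$, where $\gamma=\Gamma_*$ lies in $\Lambda$ by Chern--Weil theory.

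We have constructed a weak framing, and we may assume that $(\omega,\gamma)$ is admissible. By Proposition \ref{prop:surj}, $\A$ is isomorphic to some $\Theta(E)$, which has a framing with $a\in\cS^{-2}$.

Finally, $A^+$ parametrises the conjugacy classes of $G$, and the projection $G\to A^+$ is Lipschitz. For any framing with admissible $(\omega,\gamma)$, the holonomy around $\{x\}\times S^1$ projects to $\omega-\gamma/2r+o(r^{-1})$. So $(\omega,\gamma)$ is determined by $\A$.
\end{proof}

\begin{remark*}
By \eqref{eq:energy}, $n_0$ is then determined by $\A$ as well. Every caloron of finite energy therefore has well-defined constituent monopole numbers $n_0,\dots,n_\rk$, and by Theorem A they are all non-negative.
\end{remark*}

\end{document}
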